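\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathsf N}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{A moment-based approach to the long time behavior of a continuously observed quantum particle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic Schr\"odinger equation of a particle whose position is measured continuously. Its long time behavior is well understood for quadratic Hamiltonians. We treat every smooth potential whose derivatives of order two and higher are bounded. For all values of Planck's constant and of the measurement strength, we prove that the wave function stays localized in phase space and forgets its initial value exponentially fast. It thus becomes a function of the measurement record alone, and mixed states purify. In the semiclassical regime, it also stays close to a Gaussian packet whose center follows Newton's law on each bounded time window. The errors do not grow with time, even if the classical flow is chaotic. The proofs combine dissipative equations for the moments with contraction estimates, following a scheme introduced by Guerand, Hillairet and Mirrahimi in quantitative genetics.
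\end{abstract}

\noindent{\em 2020 M.S.C.:} 81P15, 60H15, 35B40, 81Q20, 93E11.

\section{Introduction}

\subsection{Model and question}

Consider a particle in $\R^d$ with Hamiltonian $H=\frac12|p|^2+V(x)$, where $p=-i\hbar\nabla$. When its position is monitored, it evolves according to the equation of Belavkin and Di\'osi \cite{Be,Di}:
\begin{equation}\label{main}
d\phi_t=G\phi_t\,dt+\sqrt\lambda\;x\phi_t\cdot dY_t,\qquad G=-\frac i\hbar H-\frac\lambda2|x|^2 .
\end{equation}
Here $\lambda>0$ is the strength of the measurement and $Y_t\in\R^d$ is its record. This is an It\^o equation under a reference measure $\PP_0$, for which $Y$ is a standard Brownian motion with filtration $(\mathcal F_t)$. If $\phi_0=\psi_0$ is a unit vector of $L^2(\R^d)$, the physical law of the record and the wave function are
\[
d\PP=\|\phi_t\|^2\,d\PP_0\ \text{ on }\mathcal F_t,\qquad \psi_t=\phi_t/\|\phi_t\| .
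\]
The same equation serves as a basic model of spontaneous collapse \cite{BDK}.

Without measurement, an unstable classical flow can spread a wave packet over macroscopic distances within the Ehrenfest time, of order $\log(1/\hbar)$. Measurement is expected to prevent this, and so to account for the classical tracks that one observes \cite{BHJ}. Three questions arise.
\begin{enumerate}
\item Does $\psi_t$ become localized in phase space and stay so?
\item Is $\psi_t$ eventually determined by the record, whatever the initial state?
\item For small $\hbar$, does $\psi_t$ remain a Gaussian packet obeying Newton's law, far beyond the Ehrenfest time?
\end{enumerate}
The answers are known to be positive for quadratic $V$. To our knowledge the questions are open for general potentials. We answer them positively under the assumptions below.

\subsection{Assumptions and notations}

We assume the following, for some $L>0$ and $L_3\ge0$:
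\begin{itemize}
\item[(H1)] $V\in C^\infty(\R^d;\R)$, and each derivative of $V$ of order at least $2$ is bounded;
\item[(H2)] $\|D^2V(x)\|\le L$ and $\|D^2V(x)-D^2V(y)\|\le L_3|x-y|$ for all $x,y\in\R^d$.
\end{itemize}
Assumption (H2) only names two constants provided by (H1). No convexity or integrability is required. We set
\begin{equation}\label{param}
\gamma=\hbar\lambda,\qquad \theta^2=\max(\gamma,10L),\qquad \sigma^2=\frac\theta\lambda,\qquad \kappa=\frac{\gamma}{4\theta},\qquad \e^2=\frac{L_3^2\,\theta^3}{\lambda^4\hbar^3}.
\end{equation}

Expectations under $\PP$ and $\PP_0$ are written $\E$ and $\E_0$. Scalar products are antilinear on the left, $\mathcal S$ is the Schwartz space, and $\la O\ra_t=\la\psi_t,O\psi_t\ra$. The means and the central moments are
\[
\bar x_t=\la x\ra_t,\quad \bar p_t=\la p\ra_t,\quad
M_2(t)=\big\la|x-\bar x_t|^2+\theta^{-2}|p-\bar p_t|^2\big\ra_t,\quad
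M_4(t)=\big\la|x-\bar x_t|^4\big\ra_t .
\]
For $y,k\in\R^d$ we introduce the harmonic oscillator
\[
Q_{y,k}=|x-y|^2+\big|\theta^{-1}(p-k)-(x-y)\big|^2 .
\]
The initial spread is measured by $\Delta_0=\|Q_{\bar x_0,\bar p_0}\psi_0\|$. It need not be small.

Let $Z_t=X_t+iB_t$, with $X_t,B_t$ real $d\times d$ matrices, solve
\begin{equation}\label{riccati}
\dot Z_t=-Z_t^2-D^2V(\bar x_t)+2i\gamma I,\qquad Z_0=(1+i)\theta I .
\end{equation}
By Lemma \ref{lem:ric} below, $Z_t$ is globally defined and symmetric, and $B_t>0$. The associated Gaussian packet is
\begin{equation}\label{gauss}
g_t(x)=\det\Big(\frac{B_t}{\pi\hbar}\Big)^{1/4}
\exp\frac i\hbar\Big(\bar p_t\cdot(x-\bar x_t)+\frac12(x-\bar x_t)\cdot Z_t(x-\bar x_t)\Big).
\end{equation}
We denote by $\Phi_s$ the classical flow $\dot y=k$, $\dot k=-\nabla V(y)$.

We also consider mixed states. Let $S_t\phi_0=\phi_t$ be the solution map of \eqref{main}. Given a density matrix $\rho_0=\sum_j\nu_j|f_j\ra\la f_j|$, form the operator $\sum_j\nu_j|S_tf_j\ra\la S_tf_j|$. Its trace is the density of $\PP$ on $\mathcal F_t$, and dividing by this trace gives the state $\rho_t$.

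Finally, let $\N=1+|x|^2+|p|^2$, with Hermite eigenbasis $(e_n)_{n\in\mathbb N^d}$. We fix once and for all the reference state
\[
\hat\rho_0=\sum_n\mu_n|e_n\ra\la e_n|,\qquad \mu_n=c_d\,(1+|n|)^{-2d-2},
\]
where $c_d$ normalizes the trace. Its evolution $\hat\rho_t$ is computed from the record only and involves no knowledge of the true initial state. Where the normalizing trace vanishes we put $\hat\rho_t=\hat\rho_0$.

\subsection{Main results}

The Cauchy problem is standard (see \cite{MR} for general results). We use it in the following form.

\begin{proposition}\label{prop:cauchy}
Assume (H1). For $\phi_0\in\mathcal S$, equation \eqref{main} has a unique adapted solution with continuous paths in $\mathcal S$ such that $\E_0\sup_{t\le T}\|\N^m\phi_t\|^2<\infty$ for all $m$ and $T$. It is a Markov process, and $\|\phi_t\|^2$ is a $\PP_0$-martingale. The map $S_t$ is linear and extends to an isometry from $L^2(\R^d)$ into $L^2(\PP_0;L^2(\R^d))$.
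\end{proposition}

From now on $C$ denotes constants that depend only on $d$. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Assume (H1)--(H2), and let $\hbar,\lambda>0$ be arbitrary.

\smallskip\noindent
(i) For every density matrix $\rho_0$, the quantity $\E[1-\tr(\rho_t\hat\rho_t)]$ tends to $0$ as $t\to\infty$. Moreover there are $K,c>0$, depending only on $d,\hbar,\lambda,L$, such that
\begin{equation}\label{forget}
\E\big[1-\tr(\rho_t\hat\rho_t)\big]\le Ke^{-ct}\,\tr(\rho_0\N)\qquad\text{for all }t\ge0 .
\end{equation}
(ii) For every unit vector $\psi_0\in\mathcal S$ and all $t\ge0$,
\begin{equation}\label{close}
\E\big[1-|\la g_t,\psi_t\ra|^2\big]\le C\e^2+Ce^{-\kappa t}\Big(\frac{\theta\Delta_0}{\hbar}+\frac{\e^2\Delta_0^2}{\sigma^4}\Big).
\end{equation}
If $\psi_0=g_0$, the right-hand side can be replaced by $C\e^2\min(1,\kappa t)$.

\smallskip\noindent
(iii) For each $T>0$ there is $K_T$, depending only on $d,L,T$, such that for every unit vector $\psi_0\in\mathcal S$ and all $t\ge\theta^{-1}\log(1+\Delta_0/\sigma^2)$,
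\begin{equation}\label{newton}
\E\sup_{0\le s\le T}\big|(\bar x_{t+s},\bar p_{t+s})-\Phi_s(\bar x_t,\bar p_t)\big|^2\le K_T\Big(\frac1\lambda+\lambda\hbar^2\Big).
\end{equation}
\end{theorem}

The quantity $2(1-\tr(\rho_t\hat\rho_t))$ dominates both $\tr(\rho_t-\hat\rho_t)^2$ and $1-\tr\rho_t^2$. Hence (i) says that every state purifies and approaches one and the same function of the record.

To read (ii), fix $\gamma=\hbar\lambda$ and let $\hbar\to0$. Any initial state of bounded spread, including a superposition of distant packets, is then at mean square distance $O(\hbar)$ from a Gaussian, up to a phase, at all times $t\ge O(\log(1/\hbar))$. More generally, for fixed $V$, we have $\e\to0$ if $\hbar\to0$ with $\lambda\gg\hbar^{-3/4}$, and also if $\lambda\to\infty$ with $\hbar$ fixed. Statement (iii) gives Newtonian motion for $1\ll\lambda\ll\hbar^{-2}$, and this range is optimal.

All three statements rest on moment bounds, which we state separately.

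\begin{theorem}\label{thm:mom}
Assume (H1)--(H2). For all $\hbar,\lambda>0$, every unit vector $\psi_0\in\mathcal S$ and all $t\ge0$,
\begin{equation}\label{mom}
\E\big[M_2(t)^2+M_4(t)\big]\le C\big(\sigma^4+e^{-2\theta t}\Delta_0^2\big).
\end{equation}
\end{theorem}

The width $\sigma$ is optimal up to a constant for all $\hbar,\lambda,L$ (Section \ref{sec:comp}).

\subsection{State of the art}

For the free particle, Gaussian solutions and their attracting character were studied in \cite{Di,BS,Ko98}, and almost sure convergence for general initial data is proved in \cite{BDK}. Quadratic models are also treated in \cite{HZ,DTPW}. The appearance of tracks under repeated measurements is established in \cite{BBFF}, again for quadratic Hamiltonians. These works exploit the exact solvability of the dynamics. For short-range potentials, a scattering theory was developed in \cite{Ko95}.

For general potentials, conditions for classical motion were derived in \cite{BHJ} by truncating the moment hierarchy, and were tested numerically on a chaotic system. A formal analysis of strong measurements is given in \cite{BBJ}. The rigorous semiclassical result of \cite{BFF} concerns a finite number of measurements. Correspondence beyond the Ehrenfest time is proved in \cite{HRR,GZ} for the Lindblad equation, that is, after averaging over the record. In \cite{HRR} the averaged state is approximated by a mixture of Gaussians, with an error growing linearly in time, when the diffusion constant $\lambda\hbar^2$ is much larger than $\hbar^{4/3}$. This does not describe the state conditioned on a record, which is the object of Theorems \ref{thm:main} and \ref{thm:mom}.

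Purification and stability of quantum filters are well understood in finite dimension \cite{BP,MK,vH,BFPP}. In infinite dimension the finite-dimensional criterion no longer suffices \cite{GV}, and particular models such as the one-atom maser have been treated \cite{BBP}. We know of no earlier proof of (i) for a general anharmonic potential, even without a rate.

Our method comes from the work of Guerand, Hillairet and Mirrahimi \cite{GHM} on Fisher's infinitesimal model. They first bound the central moments of a trait distribution, using a dissipation produced by the reproduction operator. They then insert these bounds into a contraction estimate, and obtain a Gaussian profile and an equation for the mean, uniformly in time. We follow these two steps, with the measurement in the role of reproduction. Two changes are needed. The equations of the central moments do not close here, so we take moments about another center, for which they obey linear inequalities. The Wasserstein contraction has no direct analogue, so we contract the area spanned by two solutions for (i), and the mean of a number operator for (ii).

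Several further ideas are borrowed. The center is a high-gain observer \cite{GHO}, and bounding an optimal filter by a suboptimal one is a known device in classical filtering \cite{SS}. Areas are used for finite-dimensional quantum trajectories in \cite{BFPP}. Our way of combining a drift condition with a local contraction is that of \cite{HM}. The operator annihilating the Gaussian was used for quadratic models in \cite{Di,HZ}.

\subsection{Plan of the paper}

Theorem \ref{thm:mom} is proved in Section \ref{sec:mom}. Section \ref{sec:area} proves Theorem \ref{thm:main}-(i), and Section \ref{sec:gauss} proves (ii) and (iii). In Section \ref{sec:comp} we test the estimates on a quadratic potential and say what remains open. Proposition \ref{prop:cauchy} is proved in Appendix \ref{sec:app}.

\section{Estimates on the moments; the proof of Theorem \ref{thm:mom}}\label{sec:mom}

Let $\phi_0\in\mathcal S$, and let $O$ be a differential operator whose coefficients and their derivatives grow at most polynomially. It\^o's formula gives
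\begin{equation}\label{ito}
d\la\phi,O\phi\ra=\la\phi,\mathcal L(O)\phi\ra\,dt+\sqrt\lambda\sum_j\la\phi,(x_jO+Ox_j)\phi\ra\,dY_j,
\end{equation}
where
\[
\mathcal L(O)=\frac i\hbar[H,O]-\frac\lambda2\sum_j[x_j,[x_j,O]] .
\]
The word \emph{drift} refers to the $dt$ term under $\PP_0$.

Let $\tau=\inf\{t:\phi_t=0\}$. The nonnegative martingale $\|\phi_t\|^2$ vanishes after $\tau$, and $\tau=\infty$ under $\PP$. We will use the following form of Gronwall's lemma. Let $\mathcal X\ge0$ be an It\^o process on $[0,\tau)$, with $\mathcal X_0$ deterministic, whose drift is at most $-b\mathcal X+\mathcal R$ with $\mathcal R\ge0$. Then
\begin{equation}\label{gron}
\E_0[\mathcal X_t1_{t<\tau}]\le e^{-bt}\mathcal X_0+\int_0^te^{-b(t-s)}\,\E_0[\mathcal R_s1_{s<\tau}]\,ds .
\end{equation}
This follows by stopping the local martingale part of $e^{bt}\mathcal X_t$ and applying Fatou's lemma.

\subsection{Time-evolution of the moments about a moving center}

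Given $(\hat x_0,\hat p_0)\in\R^{2d}$, let $(\hat x,\hat p)$ solve
\begin{equation}\label{obs}
\begin{aligned}
d\hat x&=\hat p\,dt+2\theta\Big(\frac{dY}{2\sqrt\lambda}-\hat x\,dt\Big),\\
d\hat p&=-\nabla V(\hat x)\,dt+2\theta^2\Big(\frac{dY}{2\sqrt\lambda}-\hat x\,dt\Big).
\end{aligned}
\end{equation}
This system is globally Lipschitz and does not involve $\phi$. Set
\[
u=x-\hat x,\qquad v=\theta^{-1}(p-\hat p)-u,\qquad Q_t=Q_{\hat x_t,\hat p_t}=|u|^2+|v|^2,\qquad h=\hbar/\theta .
\]
The components of $u$ commute with each other, as do those of $v$, and $[u_j,v_k]=ih\delta_{jk}$. In particular $Q_t\ge dh$. By \eqref{obs},
\[
du=-(\hat p-2\theta\hat x)\,dt-\frac\theta{\sqrt\lambda}\,dY,\qquad
dv=\big(\hat p+\theta^{-1}\nabla V(\hat x)\big)\,dt .
\]

For a polynomial $a(u,v)$, let $\Op(a)$ be its Weyl quantization, that is, the fully symmetrized operator. We recall the exact rules
\begin{gather*}
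[x_j,\Op(a)]=i\hbar\Op(\partial_{p_j}a),\qquad x_j\Op(a)+\Op(a)x_j=2\Op(x_ja),\\
\tfrac i\hbar\big[\tfrac12|p|^2,\Op(a)\big]=\Op(p\cdot\nabla_xa).
\end{gather*}
In the variables $(u,v)$ we have $\nabla_x=\nabla_u-\nabla_v$ and $\nabla_p=\theta^{-1}\nabla_v$. The drift of $\la\phi,\Op(a)\phi\ra$ is the sum of three contributions. The first comes from \eqref{ito}:
\[
\mathcal L(\Op(a))=\Op\Big(p\cdot(\nabla_u-\nabla_v)a+\frac{\lambda\hbar^2}{2\theta^2}\Delta_va\Big)+\frac i\hbar[V,\Op(a)] .
\]
The second comes from the motion of the center:
\[
\Op\Big(-(\hat p-2\theta\hat x)\cdot\nabla_ua+\big(\hat p+\theta^{-1}\nabla V(\hat x)\big)\cdot\nabla_va+\frac{\theta^2}{2\lambda}\Delta_ua\Big).
\]
The third is the covariation of these two, namely $\Op(-2\theta\,x\cdot\nabla_ua)$. Since $p-\hat p=\theta(u+v)$, the drift equals $\la\phi,\mathcal K(a)\phi\ra$ with
\begin{equation}\label{K}
\mathcal K(a)=\Op\Big(\theta(v-u)\cdot\nabla_ua-\theta(u+v)\cdot\nabla_va+\frac{\theta^2}{2\lambda}\Delta_ua+\frac{\lambda\hbar^2}{2\theta^2}\Delta_va\Big)+\frac i\hbar[U,\Op(a)] ,
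\end{equation}
where $U(x)=V(x)-\nabla V(\hat x)\cdot x$. By \eqref{param}, both diffusion coefficients in \eqref{K} are at most $\theta\sigma^2/2$. By (H2), the function $F=\nabla U$ satisfies $|F|\le L|u|$ and $|\operatorname{div}F|\le dL$.

\subsection{Time-evolution of the second moment}

Take $a_0=|u|^2+|v|^2$, so that $\Op(a_0)=Q_t$. The first order terms in \eqref{K} give $-2\theta a_0$, which is the dissipation we need. The potential contributes
\[
\Gamma:=\frac i\hbar[U,Q_t]=-\frac1\theta(F\cdot v+v\cdot F),\qquad
|\la\phi,\Gamma\phi\ra|\le\frac{2L}\theta\|u\phi\|\,\|v\phi\|\le\frac L\theta\la\phi,Q_t\phi\ra .
\]
As $L\le\theta^2$, we obtain $\mathcal K(a_0)\le-\theta Q_t+2d\theta\sigma^2$. Then \eqref{gron} yields
\begin{equation}\label{second}
\E_0\la\phi_t,Q_t\phi_t\ra\le e^{-\theta t}\la\phi_0,Q_0\phi_0\ra+2d\sigma^2\|\phi_0\|^2 .
\end{equation}

\subsection{Time-evolution of the fourth moment}

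The commutation relations give $\Op(a_0^2)=Q_t^2+dh^2$ and
\[
\sum_j(u_jQ_tu_j+v_jQ_tv_j)=Q_t^2+2dh^2\le3Q_t^2 .
\]
Since $|u|^2\le Q_t$, it follows that
\begin{equation}\label{quartic}
\big\||u|^2\phi\big\|^2+\sum_j\big\||u|\,v_j\phi\big\|^2\le3\|Q_t\phi\|^2 .
\end{equation}
Write $\Gamma=-\theta^{-1}(2F\cdot v-ih\operatorname{div}F)$. From \eqref{quartic} and $dh\|\phi\|\le\|Q_t\phi\|$ we get
\[
\|\Gamma\phi\|\le(2\sqrt3+1)\frac L\theta\|Q_t\phi\|\le\frac\theta2\|Q_t\phi\| .
\]
Hence $\frac i\hbar[U,Q_t^2]=Q_t\Gamma+\Gamma Q_t\le\theta Q_t^2$.

We now apply \eqref{K} to $a_0^2$. The first order terms give $-4\theta a_0^2$. We also have $\Delta_ua_0^2=4da_0+8|u|^2$, and likewise in $v$. Therefore
\[
\mathcal K(a_0^2)\le-3\theta Q_t^2+4(d+1)\theta\sigma^2Q_t\le-2\theta Q_t^2+4(d+1)^2\theta\sigma^4 .
\]
The constant $dh^2$ does not affect the drift, so \eqref{gron} gives
\begin{equation}\label{fourth}
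\E_0\|Q_t\phi_t\|^2\le e^{-2\theta t}\|Q_0\phi_0\|^2+2(d+1)^2\sigma^4\|\phi_0\|^2 .
\end{equation}

\subsection{The proof of Theorem \ref{thm:mom}}

Take $\phi_0=\psi_0$ and $(\hat x_0,\hat p_0)=(\bar x_0,\bar p_0)$. The left-hand side of \eqref{fourth} is then $\E\la Q_t^2\ra_t$, and $\|Q_0\phi_0\|=\Delta_0$. A second moment is smallest about the mean, so
\[
M_2(t)\le\big\la|u|^2+|u+v|^2\big\ra_t\le3\la Q_t\ra_t\le3\la Q_t^2\ra_t^{1/2}.
\]
Since $x-\bar x_t=u-\la u\ra_t$, Jensen's inequality and \eqref{quartic} give $M_4(t)\le16\la|u|^4\ra_t\le48\la Q_t^2\ra_t$. This proves \eqref{mom}. \qed

\section{Contraction of areas; the proof of Theorem \ref{thm:main}-(i)}\label{sec:area}

In this section constants may depend on $d,\hbar,\lambda,L$. For $\phi^1,\phi^2\in\mathcal S$ we define the area
\[
w(\phi^1,\phi^2)=\big(\|\phi^1\|^2\|\phi^2\|^2-|\la\phi^1,\phi^2\ra|^2\big)^{1/2}.
\]
If $w>0$, the two vectors span a plane $E$, with orthogonal projector $\Pi_E$. The spread of this plane is
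\[
\mathcal V(E)=\min_{y,k}\tfrac12\tr(\Pi_EQ_{y,k}).
\]
A minimizer $(y,k)$ is called the center of $E$. Every unit vector $\phi\in E$ satisfies $\la\phi,Q_{y,k}\phi\ra\le2\mathcal V(E)$ at the center.

For two solutions of \eqref{main} driven by the same $Y$, we write $w_t$ and $\mathcal V_t$ for their area and spread. Products containing $w_t$ are set to $0$ when $w_t=0$. By linearity, a change of the initial basis of $E$ multiplies $w_t$ by a constant and leaves $\mathcal V_t$ unchanged. For an orthonormal basis,
\begin{equation}\label{hell}
\E_0w_t\le\E_0\big[\|\phi_t^1\|\,\|\phi_t^2\|\big]\le1 .
\end{equation}
With the Markov property, this shows that $w_t$ is a supermartingale. We will prove that it loses a fixed fraction of its mean when the spread is bounded. The moment estimate then keeps the spread under control.

\subsection{Strict contraction for planes of bounded spread}

\begin{lemma}\label{lem:sep}
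For each $R>0$ there are $\delta,\Lambda>0$ with the following property. Every plane $E\subset\mathcal S$ with $\mathcal V(E)\le R^2$ has an orthonormal basis $(\phi^1,\phi^2)$ such that, for some $\ell\in\R^d$ with $|\ell|\le\Lambda$,
\[
\big|\la\phi^1,e^{i\ell\cdot x}\phi^1\ra-\la\phi^2,e^{i\ell\cdot x}\phi^2\ra\big|\ge\delta .
\]
\end{lemma}

\begin{proof}
Otherwise there are planes $E_n$ of spread at most $R^2$ for which this difference is less than $1/n$, for all orthonormal bases and all $|\ell|\le n$. A translation in phase space does not change the modulus of the difference, so we may take all the centers at $0$. Orthonormal bases of the $E_n$ are then bounded in the form domain of $\N$, which embeds compactly in $L^2$. A subsequence converges to an orthonormal pair $(f^1,f^2)$.

The densities $|f^1|^2$ and $|f^2|^2$ have the same Fourier transform, so $|f^1|=|f^2|$ a.e. The same argument applied to rotated bases gives $|f^1+f^2|=|f^1-f^2|$ and $|f^1+if^2|=|f^1-if^2|$. Thus $\overline{f^1}f^2=0$ a.e. This forces $f^1=f^2=0$, a contradiction.
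\end{proof}

\begin{lemma}\label{lem:strict}
For each $R>0$ there is $\beta\in(0,1)$ such that $\E_0w_T\le(1-\beta)w_0$ whenever $T\ge1$ and $\mathcal V_0\le R^2$.
\end{lemma}

\begin{proof}
Take $\delta,\Lambda,\ell$ and the basis $(\phi^1,\phi^2)$ from Lemma \ref{lem:sep}. We show that the two laws of the record differ by a fixed amount. Let $t_0\in(0,1]$, to be chosen later, and set $\xi=\ell/(2\sqrt\lambda\,t_0)$. Let $\phi_t$ be the solution issued from one of the two basis vectors.

\emph{Step 1.} Let $\phi_t^\pm$ solve \eqref{main} with the same initial value and with the potentials $V\mp\hbar\sqrt\lambda\,\xi\cdot x$. Consider the kernels
\[
\E_0\Big[e^{i\xi\cdot Y_t+|\xi|^2t/2}\,\phi_t(x)\overline{\phi_t(x')}\Big]\qquad\text{and}\qquad\E_0\Big[\phi_t^+(x)\overline{\phi_t^-(x')}\Big].
\]
By Proposition \ref{prop:cauchy} and It\^o's formula, both are $C^1$ in time with values in $\mathcal S(\R^{2d})$, and both solve
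\[
\partial_t\varrho=-\frac i\hbar(H_x-H_{x'})\varrho-\frac\lambda2|x-x'|^2\varrho+i\sqrt\lambda\,\xi\cdot(x+x')\varrho .
\]
This equation does not increase the $L^2(\R^{2d})$ norm, so the kernels coincide. Integrating on the diagonal, we find
\begin{equation}\label{tilt}
e^{|\xi|^2t_0/2}\,\E_0\big[e^{i\xi\cdot Y_{t_0}}\|\phi_{t_0}\|^2\big]=\E_0\la\phi_{t_0}^-,\phi_{t_0}^+\ra .
\end{equation}

\emph{Step 2.} Let $(y_t,k_t)$ be the classical trajectory starting at the center of the plane, and set
\[
n^\pm(t)=\E_0\big[\|(x-y_t)\phi_t^\pm\|^2+\|(p-k_t)\phi_t^\pm\|^2\big].
\]
The added force has modulus at most $\hbar\Lambda/(2t_0)$. By \eqref{ito} and (H2),
\[
\dot n^\pm\le(1+L)n^\pm+\frac{\hbar\Lambda}{t_0}\sqrt{n^\pm}+d\lambda\hbar^2
\le\Big(1+L+\frac1{t_0}\Big)n^\pm+\frac{\hbar^2\Lambda^2}{4t_0}+d\lambda\hbar^2 .
\]
Hence $n^\pm\le K_1^2$ on $[0,t_0]$, where $K_1$ depends on $R$ but not on $t_0$ or on the plane.

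\emph{Step 3.} Put $\ell_t=(1-t/t_0)\ell$, $O_t=e^{i\ell_t\cdot x}$ and
\[
f(t)=e^{-i\int_0^t\ell_s\cdot k_s\,ds}\;\E_0\la\phi_t^-,O_t\phi_t^+\ra .
\]
When we differentiate, the added potentials contribute $2i\sqrt\lambda\,\xi\cdot x\,O_t$, which cancels $\dot O_t$. Moreover $\mathcal L(O_t)=\frac i2(\ell_t\cdot p\,O_t+O_t\,\ell_t\cdot p)$. Therefore
\[
|f'(t)|=\tfrac12\Big|\E_0\big\la\phi_t^-,\big(\ell_t\cdot(p-k_t)\,O_t+O_t\,\ell_t\cdot(p-k_t)\big)\phi_t^+\big\ra\Big|\le\Lambda K_1 .
\]
Choose $t_0=\min(1,\delta/(4\Lambda K_1))$, so that $|f(t_0)-f(0)|\le\delta/4$. The two values of $f(0)$, for $\phi^1$ and for $\phi^2$, differ by at least $\delta$. So the two values of $f(t_0)$ differ by at least $\delta/2$. The phase factor in $f$ is the same for both vectors. By \eqref{tilt} and the martingale property, for $T\ge1$,
\[
\E_0\big|\|\phi_T^1\|^2-\|\phi_T^2\|^2\big|\ge\frac\delta2\,e^{-\Lambda^2/(8\lambda t_0)}=:\delta'.
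\]
Let $m=\E_0[\|\phi_T^1\|\,\|\phi_T^2\|]$. By the Cauchy--Schwarz inequality, the left-hand side is at most $\sqrt{(2-2m)(2+2m)}$. Thus $m\le\sqrt{1-\delta'^2/4}$, and \eqref{hell} concludes the proof.
\end{proof}

\subsection{Exponential decay of the area}

\begin{proposition}\label{prop:area}
There are $K,c>0$ such that, for every orthonormal pair in $\mathcal S$ and all $t\ge0$,
\[
\E_0w_t\le Ke^{-ct}\big(1+\sqrt{\mathcal V_0}\big).
\]
\end{proposition}

\begin{proof}
Suppose $w_t>0$, and let $a\ge b$ be the nonzero eigenvalues of $A=|\phi_t^1\ra\la\phi_t^1|+|\phi_t^2\ra\la\phi_t^2|$. Then $w_t^2=ab$, and the projector on the range of $A$ is at most $A/b$. Let $Q_t$ be as in Section \ref{sec:mom}, with \eqref{obs} started at the center of the initial plane. We get
\[
w_t^2\,\mathcal V_t\le\frac a2\tr(AQ_t)\le\frac12\tr(A)\,\tr(AQ_t).
\]
The small eigenvalue $b$ has disappeared, so the bound is useful even when the two solutions are almost parallel. The operator $Q_t$ is the same for both solutions. Hence \eqref{second} and the Cauchy--Schwarz inequality give
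\[
\E_0\big[w_t\sqrt{\mathcal V_t}\big]\le\big(2e^{-\theta t}\mathcal V_0+4d\sigma^2\big)^{1/2}.
\]
Fix $T\ge1$ with $2e^{-\theta T}\le\frac14$, and set $K_0=2\sqrt d\,\sigma$. Then
\begin{equation}\label{drift}
\E_0\big[w_T\sqrt{\mathcal V_T}\big]\le\tfrac12\sqrt{\mathcal V_0}+K_0 .
\end{equation}

Take $\beta$ from Lemma \ref{lem:strict} with $R=4K_0$. Set $\nu=\beta/(2K_0)$ and $\mathcal W_t=w_t(1+\nu\sqrt{\mathcal V_t})$. If $\sqrt{\mathcal V_0}\le4K_0$, the lemma and \eqref{drift} give
\[
\E_0\mathcal W_T\le1-\frac\beta2+\frac\nu2\sqrt{\mathcal V_0}\le\Big(1-\frac\beta2\Big)\mathcal W_0 .
\]
If $\sqrt{\mathcal V_0}>4K_0$, then \eqref{hell} and \eqref{drift} give
\[
\E_0\mathcal W_T\le1+\frac{3\nu}4\sqrt{\mathcal V_0}\le\frac{1+3\nu K_0}{1+4\nu K_0}\,\mathcal W_0 .
\]
So $\E_0\mathcal W_T\le q\,\mathcal W_0$ for a constant $q<1$. By a change of basis this holds for every initial pair. It is trivial if $w_0=0$, since dependent solutions stay dependent. The Markov property now gives $\E_0\mathcal W_{nT}\le q^n\mathcal W_0$. Intermediate times are covered because $w_t$ is a supermartingale.
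\end{proof}

\subsection{The proof of Theorem \ref{thm:main}-(i)}

For $f\in L^2(\R^d)$ define
\[
\mathcal E_t(f)=\E_0\la S_tf,(1-\hat\rho_t)S_tf\ra .
\]
Then $\mathcal E_t^{1/2}$ is a seminorm, and $\mathcal E_t(f)\le\|f\|^2$. Let $\Xi=\sum_n\mu_n\|S_te_n\|^2$ and $w_{mn}=w(S_te_m,S_te_n)$. If $\Xi=0$, all the $S_te_m$ vanish. Otherwise $w_{mn}\le\Xi/\sqrt{\mu_m\mu_n}$, and so
\[
\la S_te_m,(1-\hat\rho_t)S_te_m\ra=\frac1\Xi\sum_n\mu_nw_{mn}^2\le\sum_n\sqrt{\frac{\mu_n}{\mu_m}}\;w_{mn}.
\]
For $m\ne n$, the plane spanned by $e_m$ and $e_n$ has spread at most $K(1+|m|+|n|)$. Since $\sum_n\sqrt{\mu_n(1+|n|)}<\infty$, Proposition \ref{prop:area} yields
\[
\mathcal E_t(e_m)\le K(1+|m|)^{d+3/2}e^{-ct}.
\]

Let $f_{>J}$ be the part of $f$ carried by the $e_m$ with $|m|>J$, where $J\ge1$. The triangle and Cauchy--Schwarz inequalities give
\[
\mathcal E_t(f)^{1/2}\le KJ^{d+1}e^{-ct/2}\|f\|+\|f_{>J}\| .
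\]
Take $J=e^{ct/(4d+4)}$. Then $\mathcal E_t(f)\to0$ for every $f$. Since $\|f_{>J}\|^2\le KJ^{-1}\la f,\N f\ra$, we also have $\mathcal E_t(f)\le Ke^{-c't}\la f,\N f\ra$ for some $c'>0$. Finally, for $\rho_0=\sum_j\nu_j|f_j\ra\la f_j|$,
\[
\E\big[1-\tr(\rho_t\hat\rho_t)\big]=\sum_j\nu_j\,\mathcal E_t(f_j).
\]
The convergence follows by dominated convergence, and \eqref{forget} follows by summation. \qed

\section{Gaussian approximation and motion of the mean; the proof of Theorem \ref{thm:main}-(ii) and (iii)}\label{sec:gauss}

\subsection{Estimates on the Riccati equation}

\begin{lemma}\label{lem:ric}
Let $t\mapsto\bar x_t$ be any continuous path. The solution of \eqref{riccati} exists as long as the path does. It is symmetric and $B_t\ge\kappa I$. Set $\tilde B=B+\delta X$ with $\delta=\gamma/(12\theta^2)$. Then $\frac12B\le\tilde B\le\frac32B$, and $P=\tilde B^{-1}$ satisfies
\begin{equation}\label{lyap}
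\dot P-Z^*P-PZ\le-\gamma P^2-\kappa P
\end{equation}
in the sense of Hermitian matrices.
\end{lemma}

\begin{proof}
Let $\Omega=2i\gamma I-D^2V(\bar x_t)$, so that $\|\Omega\|\le3\theta^2$. Consider in $\C^d\times\C^d$ the linear system
\[
\dot\zeta=\eta,\qquad\dot\eta=\Omega\zeta,\qquad\eta(0)=(1+i)\theta\,\zeta(0).
\]
The quantity $b=\im(\zeta^*\eta)$ satisfies $b(0)=\theta|\zeta(0)|^2$ and $\dot b=2\gamma|\zeta|^2$. Hence $\zeta(t)\ne0$ whenever $\zeta(0)\ne0$, and the map $\zeta(0)\mapsto\zeta(t)$ is invertible. The matrix defined by $\eta=Z\zeta$ solves \eqref{riccati}. So does its transpose, and therefore $Z$ is symmetric. In particular $b=\zeta^*B\zeta$ and $\re(\zeta^*\eta)=\zeta^*X\zeta$.

Put $\omega=\eta-\theta\zeta$ and $\mathsf e=\theta^2|\zeta|^2+|\omega|^2$. Then
\[
\dot{\mathsf e}=2\theta^3|\zeta|^2+2\re(\omega^*\Omega\zeta)-2\theta|\omega|^2\le8\theta^3|\zeta|^2 .
\]
Thus $b-\gamma\,\mathsf e/(4\theta^3)$ is nondecreasing. It is nonnegative at $t=0$, hence at all times. This gives $B\ge\kappa I$, and also
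\[
|\zeta^*X\zeta|\le\theta|\zeta|^2+|\zeta||\omega|\le\frac{3\mathsf e}{2\theta}\le\frac{6\theta^2}\gamma\,\zeta^*B\zeta .
\]
The bounds on $\tilde B$ follow.

Let $\mathcal D=\dot{\tilde B}+Z^*\tilde B+\tilde BZ$. Since $\dot\zeta=Z\zeta$ and $\delta L\le\gamma/2$,
\[
\zeta^*\mathcal D\zeta=\frac d{dt}\,\zeta^*\tilde B\zeta
=2\gamma|\zeta|^2+\delta\big(|\eta|^2-\zeta^*D^2V\zeta\big)
\ge\frac{3\gamma}2|\zeta|^2+\delta|\eta|^2
\ge\gamma|\zeta|^2+\frac\gamma{\sqrt6\,\theta}|\zeta||\eta| .
\]
As $\zeta^*\tilde B\zeta\le\frac32|\zeta||\eta|$, we obtain $\mathcal D\ge\gamma I+\kappa\tilde B$. The right-hand side is real, so the complex conjugate $\overline{\mathcal D}=\dot{\tilde B}+Z\tilde B+\tilde BZ^*$ obeys the same inequality. Since $\dot P-Z^*P-PZ=-P\overline{\mathcal D}P$, this proves \eqref{lyap}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}-(ii)}

\emph{Step 1. A bound on the distance to $g_t$.} Let $A=p-Z_tx$. Its components satisfy $[A_j,A_k]=0$ and $[A_j,A_k^*]=2\hbar B_{jk}$. Therefore $(2\hbar B)^{-1/2}(A-\la A\ra_t)$ is a system of annihilation operators, whose vacuum is $g_t$. The corresponding number operator is at least $1-|g_t\ra\la g_t|$. Replacing $\la A\ra_t$ by another vector $\alpha\in\C^d$ can only increase its mean in the state $\psi_t$. Using $B^{-1}\le\frac32P$, we find that for every $\alpha$,
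\begin{equation}\label{number}
1-|\la g_t,\psi_t\ra|^2\le\frac1{2\hbar}\big\|B^{-1/2}(A-\alpha)\psi_t\big\|^2\le\frac1\hbar\big\|P^{1/2}(A-\alpha)\psi_t\big\|^2 .
\end{equation}

\emph{Step 2. A damped equation.} We work under $\PP_0$ on $[0,\tau)$, with $\phi_0=\psi_0$. Let $\alpha_t$ solve the linear equation
\[
d\alpha=\big(-Z\alpha-\nabla V(\bar x)+D^2V(\bar x)\bar x\big)dt-i\hbar\sqrt\lambda\,dY,\qquad\alpha_0=\bar p_0-Z_0\bar x_0,
\]
and set $\chi=(A-\alpha)\phi\in L^2(\R^d;\C^d)$. We have
\[
[A_j,x_k]=-i\hbar\delta_{jk},\qquad[A,G]=-\nabla V(x)-Zp+i\gamma x .
\]
In It\^o's formula for $\chi$, the noise of $\alpha$ cancels the term $\sqrt\lambda\,[A,x\cdot dY]\phi$. The covariation of $-\alpha$ and $\phi$ adds $i\gamma x\phi\,dt$. Hence
\begin{multline*}
d\chi=(G\,dt+\sqrt\lambda\,x\cdot dY)\chi\\
+\big(-\nabla V(x)-Zp+2i\gamma x-\dot Zx+Z\alpha+\nabla V(\bar x)-D^2V(\bar x)\bar x\big)\phi\,dt .
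\end{multline*}
By \eqref{riccati}, this reduces to
\begin{equation}\label{chi}
d\chi=(G\,dt+\sqrt\lambda\,x\cdot dY)\chi-Z\chi\,dt-r\phi\,dt,
\end{equation}
where $r=\nabla V(x)-\nabla V(\bar x)-D^2V(\bar x)(x-\bar x)$. By (H2), $|r|\le\frac12L_3|x-\bar x|^2$.

\emph{Step 3. Contraction.} Let $\mathcal X=\la\chi,P\chi\ra$. The first term of \eqref{chi} acts on each component as in \eqref{main}, so it contributes no drift to the products $\la\chi_j,\chi_k\ra$. By \eqref{lyap}, the drift of $\mathcal X$ is at most
\[
-\gamma\|P\chi\|^2-\kappa\mathcal X+2\|P\chi\|\,\|r\phi\|\le-\kappa\mathcal X+\frac{L_3^2}{4\gamma}\,M_4\,\|\phi\|^2 .
\]
Combining this with \eqref{gron} and \eqref{number}, we obtain
\begin{equation}\label{duh}
\E\big[1-|\la g_t,\psi_t\ra|^2\big]\le\frac{e^{-\kappa t}\mathcal X_0}\hbar+\frac{L_3^2}{4\gamma\hbar}\int_0^te^{-\kappa(t-s)}\,\E M_4(s)\,ds .
\end{equation}

In the notation of Section \ref{sec:mom}, with center $(\bar x_0,\bar p_0)$, we have $\chi_0=\theta(v-iu)\psi_0$. Thus $\|\chi_0\|^2=\theta^2(\la Q_0\ra_0-dh)\le\theta^2\Delta_0$, and $\mathcal X_0\le2\theta\Delta_0$. We insert \eqref{mom} into \eqref{duh} and use
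\[
\int_0^te^{-\kappa(t-s)-2\theta s}\,ds\le\frac{e^{-\kappa t}}\theta,\qquad
\frac{L_3^2\sigma^4}{4\gamma\hbar\kappa}=\e^2,\qquad\kappa\le\theta .
\]
This gives \eqref{close}.

If $\psi_0=g_0$, then $\mathcal X_0=0$ and $\Delta_0=dh\le d\sigma^2$. So $\E M_4\le C\sigma^4$ at all times, and \eqref{duh} gives the bound $C\e^2(1-e^{-\kappa t})\le C\e^2\min(1,\kappa t)$. \qed

\subsection{The proof of Theorem \ref{thm:main}-(iii)}

By \eqref{ito} with $O=1$ and Girsanov's theorem, $W_t=Y_t-2\sqrt\lambda\int_0^t\bar x_s\,ds$ is a Brownian motion under $\PP$. It\^o's formula for a quotient then gives
\begin{equation}\label{means}
d\bar x=\bar p\,dt+2\sqrt\lambda\,\Sigma^{xx}dW,\qquad d\bar p=-\la\nabla V\ra\,dt+2\sqrt\lambda\,\Sigma^{px}dW,
\end{equation}
where $\Sigma^{xx}$ and $\Sigma^{px}$ are the symmetrized covariance matrices of $\psi_t$. Their Hilbert--Schmidt norms are at most $M_2$ and $\theta M_2$ respectively. In addition, $|\la\nabla V\ra-\nabla V(\bar x)|^2\le L^2M_2$.

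For the times considered in (iii), Theorem \ref{thm:mom} gives $\E M_2^2\le C\sigma^4$. The classical vector field is globally Lipschitz. By Doob's inequality and Gronwall's lemma, the left-hand side of \eqref{newton} is at most
\[
K_T\big(\sigma^2+\lambda(1+\theta^2)\sigma^4\big)=K_T\,\frac{\theta+\theta^2+\theta^4}\lambda .
\]
Since $\theta^2\ge10L$ and $\theta^4\le100L^2+\lambda^2\hbar^2$, this proves \eqref{newton}. \qed

\section{A comparison with a quadratic potential}\label{sec:comp}

Take $V=-\frac L2|x|^2$, and let $z$ be the square root of $L+2i\gamma$ with positive real part. Then $\re z\,\im z=\gamma$, and $\re z$ is comparable to $\theta$. The matrix $zI$ is a constant solution of the differential equation in \eqref{riccati}, and $r=0$ in \eqref{chi}. A Gaussian with matrix $zI$ therefore keeps its shape forever, with
\[
\Sigma^{xx}=\frac{\re z}{2\lambda}\,I,\qquad\Sigma^{px}=\frac{(\re z)^2}{2\lambda}\,I .
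\]
Its position variance is comparable to $\sigma^2$, so the first term in \eqref{mom} cannot be improved. In \eqref{means}, each component of the momentum receives a noise of intensity $(\re z)^4/\lambda$. For fixed $L$ this is comparable to $\lambda^{-1}+\lambda\hbar^2$, so \eqref{newton} is sharp as well.

This example has $\e=0$, and so it does not test the first term in \eqref{close}. For $\gamma\le10L$ and $\psi_0=g_0$, Theorem \ref{thm:main}-(ii) bounds the error by a constant times
\[
\min\Big(\frac t{\lambda^3\hbar^2},\frac1{\lambda^4\hbar^3}\Big).
\]
The first bound is small as soon as $\lambda\gg\hbar^{-2/3}$, for times $t\ll\lambda^3\hbar^2$. This is the threshold $\lambda\hbar^2\gg\hbar^{4/3}$ of \cite{HRR}, now reached for the conditioned state. The second bound holds at all times but requires $\lambda\gg\hbar^{-3/4}$. We do not know whether the Gaussian approximation is uniform in time between these two thresholds.

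Two other limitations should be noted. The rate $c$ in \eqref{forget} is not explicit, because Lemma \ref{lem:sep} uses compactness. Potentials with unbounded Hessian are not covered.

\appendix
\section{The Cauchy problem; the proof of Proposition \ref{prop:cauchy}}\label{sec:app}

For $m\in\mathbb Z$, let $\mathcal H^m$ be the completion of $\mathcal S$ for the norm $\|f\|_m=\|\N^mf\|$. By (H1) and the Leibniz rule, the operators $x_j$, $G$ and $[H,\N]$ are bounded from $\mathcal H^{m+1}$ to $\mathcal H^m$ for $m\ge0$. The same holds for their adjoints, and hence for all $m\in\mathbb Z$ by duality.

Let $m\ge1$. We have $[H,\N^{2m}]=\sum_{j=0}^{2m-1}\N^j[H,\N]\N^{2m-1-j}$. The operator $[x_j,[x_j,\N^{2m}]]$ is a polynomial in $(x,p)$ of degree at most $4m$. Therefore, for $f\in\mathcal S$,
\begin{equation}\label{diss}
2\re\la\N^{2m}f,Gf\ra+\lambda\sum_j\|x_jf\|_m^2=\la f,\mathcal L(\N^{2m})f\ra\le K_m\|f\|_m^2 .
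\end{equation}

Let $\Pi_n$ be the spectral projector of $\N$ on $[0,n]$. Solve the finite-dimensional equation
\[
d\phi^n=\Pi_nG\phi^n\,dt+\sqrt\lambda\,\Pi_nx\phi^n\cdot dY,\qquad\phi_0^n=\Pi_n\phi_0 .
\]
The projector $\Pi_n$ is orthogonal in each $\mathcal H^m$, so \eqref{diss} gives $\E_0\|\phi_t^n\|_m^2\le e^{K_mt}\|\phi_0\|_m^2$. A subsequence thus converges weakly in $L^2(\PP_0\otimes dt;\mathcal H^m)$, on bounded time intervals and for every $m$, to an adapted process $\phi$. The time integral and the It\^o integral are bounded linear maps, so $\phi$ solves \eqref{main} in integral form in each $\mathcal H^m$. The right-hand side of that identity provides a version with continuous paths in every $\mathcal H^m$. Doob's inequality gives $\E_0\sup_{t\le T}\|\phi_t\|_m^2<\infty$.

It\^o's formula \eqref{ito} is then valid. By the Burkholder--Davis--Gundy inequality, its stochastic integral is a true martingale. Since $\mathcal L(1)=0$, the process $\|\phi_t\|^2$ is a martingale. Applying this to the difference of two solutions gives uniqueness, and hence linearity and the isometry property. The same arguments apply from any starting time, with random initial data. The Markov property follows from uniqueness and the independence of the increments of $Y$. \qed

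\end{document}
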